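\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{{\bf R}}
\newcommand{\T}{{\bf T}}
\newcommand{\E}{{\bf E}\,}
\newcommand{\Cov}{{\rm Cov}}
\newcommand{\HH}{{\cal H}}
\newcommand{\VV}{{\cal V}}
\newcommand{\FF}{{\cal F}}
\newcommand{\LL}{{\cal L}}
\newcommand{\DD}{{\cal D}}
\newcommand{\ip}[2]{\langle\!\langle #1,#2\rangle\!\rangle}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{center}
{\bf\LARGE On the ergodicity and the conserved quantities of an infinite
Newtonian gas in three dimensions}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

{\bf 1. }Consider infinitely many particles of unit mass in $\R^3$, which
move according to Newton's equations
\begin{equation}\label{newton}
\dot x_i=v_i,\qquad \dot v_i=-\sum_{j\ne i}\nabla V(x_i-x_j).
\end{equation}
Here $V\ge0$ is an even pair potential. The configuration
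$\omega=\{(x_i,v_i)\}$ is distributed according to the Gibbs state $\mu$
with inverse temperature $\beta$ and a small but fixed activity $z$. The
velocities are independent, with the Maxwellian probability density $m(v)$.

For large classes of potentials these equations define a flow $\Phi_t$
preserving $\mu$; see [S3], [L], [Al]. Two questions about this flow go back
to its construction. Is it ergodic? Are the number of particles, the
momentum and the energy its only extensive conserved quantities? A positive
answer to the second question is the hypothesis under which the linearized
Euler equations are obtained from (\ref{newton}); see [Sp, Part I, Ch. 7].

Ergodicity is known for infinite systems that can be solved explicitly: the
ideal gas [V-S], hard rods on the line [S2], [AGL], and harmonic crystals
[L-L]. These have infinitely many conserved quantities. The ergodicity of
finitely many hard balls [Sim] comes with no estimate uniform in their
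number. Gurevich and Suhov [G-S] classified stationary states within a class
of Gibbs fields with regular potentials, which does not cover merely square
integrable invariants. Doyon [D] proved that the Euler-scale correlations of
one-dimensional systems with suitable clustering are governed by the space of
all conserved quantities, whatever this space may be.

More is known when the problem is changed. If a conservative noise is added
to the dynamics, one can classify the stationary states and derive the Euler
equations [OVY], [FFL], [L-O], and for chains of oscillators also their
linearization [O-X]. For hard spheres without noise, linear hydrodynamics has
been derived in limits where the volume fraction tends to zero [BGS], [BGSS].
For a deterministic interacting gas in $\R^3$ at fixed density, we know of no
published example of a potential for which either question has a positive
answer. See [P-S] for a recent account of the difficulty.

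\medskip

{\bf 2. }We construct potentials for which both answers are positive. They
are sums of square barriers,
\begin{equation}\label{step}
V=\sum_k\delta_k\,{\bf 1}_{B(a_k,r_k)},\qquad \delta_k>0,\quad r_k\le1.
\end{equation}
The family of balls is locally finite, their bounding spheres are disjoint,
and $V$ is even. We call such $V$ a {\it step potential}. Equations
(\ref{newton}) have their usual meaning for such potentials. The particles
move freely until some $x_i-x_j$ reaches one of the spheres. Then the two
particles receive opposite impulses along the normal, with conservation of
energy; the pair crosses the sphere if it has enough energy, and is reflected
otherwise. As for hard spheres, the motion of finitely many particles is
defined for almost all data, has finitely many collisions in finite time, all
simple and transversal, and preserves the Liouville measure.

Let $V_0$ be any step potential with all $a_k=0$, that is, any nonincreasing
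radial step function supported in the unit ball. Write $B_r=B(0,r)$.

\medskip

{\bf Theorem 1. }{\sl There is $z_0>0$, depending only on $V_0$, such that
for every $A_0>0$ there is a step potential $V$ with
$$V=V_0\ \hbox{ in }B_{A_0},\qquad 0\le V(x)-V_0(x)\le e^{1-|x|},$$
which has the following property. For all $\beta>0$ and $0<z<z_0$ the flow
$\Phi_t$ is ergodic, and moreover weakly mixing, with respect to $\mu$.}

\medskip

Let $\FF_\Lambda$ be the $\sigma$-algebra generated by the particles in
$\Lambda$. A function is {\it local} if it is $\FF_\Lambda$-measurable for
a bounded $\Lambda$. We denote translations by $T_x$ and put
$g_t=g\circ\Phi_t$.

\medskip

{\bf Definition 1. }{\sl The space $\HH$ of extensive observables is the
Hilbert space generated by the bounded local functions with the scalar product
$$\ip fg=\int\Cov(f,T_xg)\,dx.$$}

This is the space used in [Sp] and [D]. We shall see in Section 4 that the
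flow acts on it by unitary operators. Let $\Pi$ be the orthogonal projection
onto the invariant vectors. Put
$$e_i=\Big(1,\ v_i,\ \tfrac12|v_i|^2+\tfrac12\sum_{j\ne i}V(x_i-x_j)\Big),
\qquad {\bf e}=({\bf e}^0,\dots,{\bf e}^4)=\sum_{x_i\in[0,1)^3}e_i.$$

{\bf Theorem 2. }{\sl The potential in Theorem 1 can be chosen so that, for
all $\beta>0$ and $0<z<z_0$, the invariant vectors of $\HH$ are exactly the
linear combinations of ${\bf e}^0,\dots,{\bf e}^4$.}

\medskip

For a Schwartz function $\varphi:\R^3\to\R^5$ define the fluctuation field
$$Y^\eps_0(\varphi)=\eps^{3/2}\Big(\sum_i\varphi(\eps x_i)\cdot e_i
-\E\sum_i\varphi(\eps x_i)\cdot e_i\Big),\qquad
Y^\eps_t=Y^\eps_0\circ\Phi_{t/\eps}.$$
Let $P$ be the thermodynamic pressure. Let ${\sf A}_\alpha$, $\alpha=1,2,3$,
be the Jacobian matrix of the $\alpha$-th component of the Euler flux
$(\rho u,\ \rho u\otimes u+P\,{\rm Id},\ (E+P)u)$ with respect to
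$(\rho,\rho u,E)$, taken at the equilibrium values.

\medskip

{\bf Theorem 3. }{\sl For the potential and the parameters of Theorem 2, the
fluctuations obey the linearized Euler equations. That is, if
$\partial_t\varphi_t=\sum{\sf A}^T_\alpha\partial_\alpha\varphi_t$ and
$\varphi_0=\varphi$, then for every $t$
$$\lim_{\eps\to0}\E\big|Y^\eps_t(\varphi)-Y^\eps_0(\varphi_t)\big|^2=0.$$}

There is no noise here, and neither the potential nor the density depends on
$\eps$. On the other hand, the tail of $V$ is specially constructed, is not
radial, and has infinite range. We prove nothing about $V_0$ itself.

\medskip

{\bf 3. }The tail is built in countably many steps, in the manner of [A-K].
Let $\VV$ be the class of step potentials such that
\begin{equation}\label{class}
\sum_k r_k^2e^{|a_k|}\le M,\qquad V(x)\le Me^{-|x|}.
\end{equation}
We fix $M\ge3$ so that $V_0\in\VV$ and the sum for $V_0$ is at most $M-1$.
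The number $z_0$ will depend only on $M$. Let $\sigma_f$ be the spectral
measure of $f-\E f$ for the flow in $L^2(\mu)$. One step of the construction
is the following theorem.

\medskip

{\bf Theorem 4. }{\sl Let $V\in\VV$ have compact support, and let its sum in
(\ref{class}) be less than $M$. Let $f$ be a bounded continuous local
function, $K$ a compact subset of $(0,z_0)\times(0,\infty)\times\R$, and
$\eta>0$. Then for every sufficiently large $A$ there are a number $A'>A$ and
a step potential $W\le e^{1-|x|}$, supported in $A-1<|x|<A'$, whose sum in
(\ref{class}) is less than $\eta$, with the following property.

For every potential in $\VV$ equal to $V+W$ in $B_{A'}$, and every
$(z,\beta,\nu)\in K$,
\begin{equation}\label{goal}
\sigma_f(\{\nu\})<\eta,\qquad
\min_{c\in\R^5}\|\Pi f-c\cdot{\bf e}\|_\HH^2<\eta .
\end{equation}}

Theorems 1 and 2 follow from it. Take a countable family of bounded
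continuous local functions which approximates every bounded local function in
$L^4(\mu)$, with supports in a fixed bounded set, for every $\mu$. For
instance, take functions of finitely many sums $\sum_i\theta(x_i,v_i)$, with
the outer functions and the $\theta$ from countable dense sets. This family
is dense in $L^2(\mu)$ and, by (G3) below, in $\HH$. List it as
$f_1,f_2,\dots$, each member occurring infinitely often.

Starting from $V_0$, apply Theorem 4 successively with $f_n$, with
$\eta=2^{-n}$, and with compact sets $K_n$ increasing to the whole parameter
set. Each time take $A-1$ larger than $A_0$ and than all the previous $A'$.
The resulting potential belongs to $\VV$ and satisfies (\ref{goal}) for
every $n$. Hence no $\sigma_f$ has an atom, which is weak mixing, and
$\Pi\HH$ lies in the span of the ${\bf e}^a$. The ${\bf e}^a$ are themselves
invariant, as is shown in Section 4.

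The perturbation $W$ will be a sparse cloud of very small barriers. The proof
of Theorem 4 has three parts. In Section 4 we reduce the problem to a torus,
uniformly in the potential. In Section 5 we show that on a torus the cloud
acts as a noise, which makes distant particles collide at random. In Section
6 we show that this noise leaves only the five classical invariants.

\medskip

{\bf 4. }Let $V\in\VV$, and let the space be either $\R^3$ or a torus $\T_L$
of side $L$. In the second case we require $V$ to be supported in $B_{L/2}$.
We call such a pair a {\it system}. Let $S$ be the union of the closed balls
in (\ref{step}), so that $\int_Se^{|x|}dx\le CM$. Unless stated otherwise,
constants in this section depend only on $M$ and on a compact interval
containing $\beta$.

We use the construction of $\mu$ from [FFG]. Particles are proposed at the
rate $z\,dx\,m(v)dv$ and live for an exponential time of mean one. A particle
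proposed at $x$ is accepted with probability $\exp(-\beta\sum V(x-y))$, the
sum being over the accepted particles alive at that moment. Its fate depends
only on its ancestors: the proposed particles alive at its birth with
$x-y\in S$, their ancestors, and so on. If these families are finite, then
the accepted particles alive at a given moment have the Gibbs law. The same
holds in a cube with any boundary condition.

The expected number of $n$-th generation ancestors of the particles in a set
$D$, weighted by the exponential of their distance from $D$, is at most
$z|D|(z\int_Se^{|x|}dx)^n$. So for small $z_0$ we have the following
properties.

\medskip

(G1) The state $\mu$ is dominated by the Poisson process. Its $n$-particle
correlation density is at most
$z^n\exp(-\beta\sum_{i<j}V(x_i-x_j))\prod m(v_i)$.

(G2) If the potentials of two systems agree in $B_{2R}$ and their sides are
at least $8R$, then their Gibbs states can be coupled to coincide in
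$B_{R/2}$ with probability at least $1-Ce^{-cR}$.

(G3) If $g$ is $\FF_D$-measurable and $g'$ is $\FF_{D'}$-measurable, then
$$|\Cov(g,g')|\le C(|D|+|D'|)^{1/2}e^{-c\,{\rm dist}(D,D')}\|g\|_4\|g'\|_4 .$$

(G4) If $V$ has compact support and $g$ is bounded and local, then
$\|\E(g|\FF_{\Lambda^c})-\E g\|_\infty$ is exponentially small in the side of
the centered cube $\Lambda$.

\medskip

We also use the standard identity [N-Z], in which $\xi=(x,v)$:
\begin{equation}\label{gnz}
\E\sum_{\xi\in\omega}\psi(\xi,\omega\setminus\xi)
=z\,\E\int\psi(\xi,\omega)\,e^{-\beta\sum_kV(x-x_k)}m(v)\,d\xi .
\end{equation}

Now we turn to the dynamics. We use clusters, as in [S3], but we need a bound
which involves only the cross sections of the barriers. Let $D'\subset D$ be
bounded sets; $D$ may be the whole torus. Let the finite configurations
$\omega\cap D$ and $\omega\cap D'$ move separately during the time $[0,\tau]$.
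Link two particles if, in at least one of the two motions, their relative
position belongs to $S$ at some moment. The connected components are called
{\it clusters}. For a set $G$ of particles let $w(G)$ be their number plus
their initial energy. Let $\ell(G)$ be the diameter of the set of all points
which they visit in the two motions.

\medskip

{\bf Theorem 5. }{\sl If $z_0=z_0(M)$ is small, there are $\tau,c,C>0$ such
that for every set $B$
$$\E\sum_{x_i\in B\cap D}e^{c\,w(G_i)+c\,\ell(G_i)}\le Cz|B|,$$
where $G_i$ is the cluster of the particle $i$.}

\medskip

A cluster moves as if it were alone. By (G1), we may therefore integrate over
all finite configurations which contain the particle $i$ and form one cluster.
We allow each particle to be present or absent in the second motion, which
costs a factor $2$ per particle. Split the configuration into {\it blocks},
the components for the links existing at $t=0$. Let there be $s$ blocks, with
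weights $w_1,\dots,w_s$ and initial diameters $\ell_1,\dots,\ell_s$. The
weight of the cluster is $w=\sum w_a$.

Put $\theta=\min(1,\beta/2)$. Let $Z$ be the integral of
$e^{\theta w_1+\ell_1}$ over all blocks with the position of one particle
fixed. Each particle contributes a factor at most $2\cdot2^{3/2}ez$, and a
block has a spanning tree with all edges in $S$. Hence
$$Z\le\sum_{n\ge1}\frac{n^{n-2}}{(n-1)!}(2^{5/2}ez)^n(CM)^{n-1}\le Cz,$$
if $z_0$ is small. This condition does not involve $\beta$.

Now fix the blocks up to translations, and integrate over the translations in
the order in which the blocks merge. Two groups $G,G'$ move independently
until they merge. Since $V\ge0$, conservation of energy gives
$\sum_{j\in G}|v_j|\le w(G)$ in both motions. The relative translations for
which the first contact of $G$ and $G'$ occurs during $dt$, through the $k$-th
ball, have volume at most $\pi r_k^2\sum|v_j-v_{j'}|\,dt$. Here the sum is
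over $j\in G$, $j'\in G'$ and the two motions. If we give this contact the
weight $e^{|a_k|+1}$ and sum over $k$, then by (\ref{class}) we obtain at most
$Cw(G)w(G')\,dt$.

The integral over the ordered merging times is $\tau^{s-1}/(s-1)!$. The sum
of $\prod w(G)w(G')$ over the orders of merging is $(s-1)!$ times the sum,
over all trees on the blocks, of the products of $w_aw_b$ over the edges. By
Cayley's formula, the weighted integral over translations is at most
$$(C\tau)^{s-1}w^{s-2}\prod_aw_a\le (C'\tau)^{s-1}(s-1)!\,e^{2\theta w/3}.$$
The diameter $\ell$ of the cluster is at most $\sum\ell_a+2\tau w$ plus the
sum of $|a_k|+1$ over the merging contacts. Take $\tau\le1$ and
$c=\theta/9$. The $s-1$ blocks which do not contain $i$ are unordered, which
cancels the factor $(s-1)!$. So the expectation is at most
$|B|\sum_s(C'\tau)^{s-1}Z^s$, and Theorem 5 follows for small $\tau$.

\medskip

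Take $D'=B_r$, $r\ge1$. A cluster which starts inside $B_r$ moves in the same
way in both motions. By Theorem 5, the probability that some other cluster
visits $B_{r-d}$ is at most $Cr^2e^{-cd}$. Thus
\begin{equation}\label{window}
\begin{array}{c}
\hbox{with probability at least $1-Cr^2e^{-cd}$, the motions of $\omega\cap D$ and}\\
\hbox{$\omega\cap B_r$, and their $e_i$, coincide in $B_{r-d}$ for $0\le t\le\tau$.}
\end{array}
\end{equation}
In $\R^3$ take $D=B_{r+1}$ and $d=r/2$. By Theorem 5 and the Borel--Cantelli
lemma, the trajectory and the cluster of each particle in the motion of
$\omega\cap B_r$ are almost surely the same for all large integers $r$. The
limit is a solution of (\ref{newton}), and this is our definition of $\Phi_t$
for $0\le t\le\tau$. Its clusters satisfy the bound of Theorem 5, and
(\ref{window}) holds with $D=\R^3$.

Compare it with the system on $\T_L$ in which only the balls with $|a_k|<L/3$
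are kept. By (G2) and (\ref{window}), the two motions coincide in any fixed
ball with probability tending to one as $L\to\infty$. So $\Phi_t$ preserves
$\mu$ and commutes with translations. We define it for all $t$ by iteration
and time reversal.

\medskip

{\bf Theorem 6. }{\sl Let two systems be coupled as in (G2), and let
$|t|\le t_0$. With probability at least $1-Ce^{-cR}$, their configurations at
time $t$, together with the $e_i$, coincide in $B_{R/4}$, and are given there
by a fixed function of the initial configuration in $B_{R/2}$. The constants
now depend also on $t_0$.}

\medskip

Indeed, divide the time into $n$ intervals of length at most $\tau$, and put
$d=R/(4n)$. Suppose that at the beginning of an interval the configurations
coincide in $B_r$, where $R/4<r\le R/2$. Both have Gibbs laws, so
(\ref{window}) compares each motion with the motion of their common part in
$B_r$. By Theorem 5, this part stays in $B_R$ up to an exponentially small
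probability, and there the two systems have the same equations. So at the end
of the interval the configurations coincide in $B_{r-d}$. Induction proves
Theorem 6. The same comparison transfers the group property from the torus to
$\R^3$.

Call a function {\it quasi-local} if it has all moments and is approximated
in $L^4$ by $\FF_{B_R}$-measurable functions faster than any power of $1/R$.
By (G3), such functions have rapidly decaying covariances and define elements
of $\HH$. The ${\bf e}^a$ are quasi-local, and by Theorem 6 the flow preserves
quasi-locality. Since it also preserves covariances, it is unitary on $\HH$.

Let $f$ be bounded and local, and let $F=f-c\cdot{\bf e}$. By Theorem 6 and
(G3), $\Cov(F,T_xF_t)$ decays exponentially in $x$, uniformly over all
systems and $|t|\le t_0$. On a torus we define $\ip\cdot\cdot$ by the integral
over the torus. Then for two systems as in (G2), the values of $\Cov(f,f_t)$,
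and also those of $\ip F{F_t}$, differ by a quantity which tends to zero as
$R\to\infty$, uniformly in the potentials. In particular the ${\bf e}^a$ are
invariant in $\HH$, because they are so on tori.

For $\lambda>0$ define
\begin{equation}\label{psi}
\Psi^{\rm loc}={\rm Re}\ \lambda\!\int_0^\infty\! e^{-(\lambda+i\nu)t}
\Cov(f,f_t)\,dt,\qquad
\Psi^{\rm ext}=\lambda\!\int_0^\infty\! e^{-\lambda t}\ip F{F_t}\,dt .
\end{equation}
For fixed $\lambda$ and $c$, the uniform comparison of two systems holds for
these quantities too. By the spectral theorem, in $\R^3$
\begin{equation}\label{spec}
\sigma_f(\{\nu\})\le\Psi^{\rm loc},\qquad
\|\Pi f-c\cdot{\bf e}\|_\HH^2\le\Psi^{\rm ext}.
\end{equation}

\medskip

{\bf 5. }From now on let $V\in\VV$ be supported in $B_{A-1}$, and let
$L>3A+12$. Put
$$\kappa(a)=e^{-2|a|}\ \hbox{ for }A<|a|<L/3,\qquad \kappa(a)=0\
\hbox{ otherwise.}$$
Take a Poisson cloud of pairs of centers $\pm a$ with intensity
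$h^{-2}\kappa(a)\,da$. Delete the centers which have another center within
the distance $3h$. Let $W_h$ be the sum of $e^{-|a|}{\bf 1}_{B(a,h)}$ over
the remaining centers. It is a step potential, and $W_h\le e^{1-|x|}$ for
$h\le1$.

\medskip

{\bf Definition 2. }{\sl The noisy gas is the following Markov process on
$\T_L$. The particles move with the potential $V$. In addition, each pair
with relative position $y$ and relative velocity $u$ jumps at the rate
$\kappa(y)|u|\,db$, where $b$ ranges over the unit disc orthogonal to $u$. At
a jump the positions and the total momentum of the pair are unchanged, and $u$
is deflected as in the scattering with impact parameter $b$ by a barrier of
radius one and height $e^{-|y|}$.}

\medskip

Its generator is $\LL+{\cal S}$, where $\LL$ generates the flow, and
$${\cal S}=\sum_{i<j}\pi\kappa(x_i-x_j)\,|v_i-v_j|\,(K_{ij}-1).$$
Here $K_{ij}$ is a rotation invariant Markov operator acting on the direction
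of $v_i-v_j$. It is symmetric in $L^2(\mu)$. The deflection angle is piecewise
analytic and piecewise strictly monotone in $|b|$. Hence $K_{ij}$ fixes only
functions which do not depend on this direction, as one sees from spherical
harmonics. The process preserves $\mu$, the particle number, the momentum and
the energy. The operator ${\cal S}$ is bounded on each set where the number
and the energy are bounded. Let $P_t$ be the semigroup of the process.

\medskip

{\bf Theorem 7. }{\sl Fix $L,z,\beta$ and $t\ge0$. For bounded continuous
$g,g'$, the expectation $\E(g'g_t)$ for the deterministic gas on $\T_L$ with
the potential $V+W_h$ converges in probability, as $h\to0$, to the expectation
$\E(g'P_tg)$ for the noisy gas.}

\medskip

We follow Gallavotti's argument for the Lorentz gas [G]. In a force field
this argument can fail because of recollisions [D-R], so we begin by excluding
them.

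Fix the number $N$ of particles, and let $y_p$ be the relative position of a
pair $p$. A path of the noisy gas on $[0,t]$ is determined by the initial
state and by the {\it data} $(p_k,t_k,b_k)$, $k=1,\dots,n$, of its jumps. We
claim that for almost all initial states and data
\begin{equation}\label{norec}
y_p(s)\ne\pm y_{p_k}(t_k)\qquad\hbox{whenever }0\le s\le t,\quad (p,s)\ne(p_k,t_k).
\end{equation}

The $k$-th jump is the reflection of $y_{p_k}$ from a plane through the point
$y_{p_k}(t_k)$. The passage from $(t_k,b_k)$ to this plane is almost
everywhere a local diffeomorphism. So we may work in countably many charts, in
which the planes are fixed and serve as flat mirrors. In such a chart, replace
the initial state by the time $t_k$ and the state
$({\bf x},{\bf v})\in\T_L^N\times\R^{3N}$ just after the $k$-th jump. This too
is a local diffeomorphism, with ${\bf x}$ ranging over a hypersurface. For
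$s=t_k$, the failure of (\ref{norec}) is a condition of codimension three on
${\bf x}$, so it has measure zero.

For $s\ne t_k$ we use the monotone quadratic form of dispersing billiards
[S1]. Every collision takes place on a hypersurface $\psi({\bf x})=0$. For a
barrier, $\psi=|x_i-x_j-a|-r$ is convex, and
${\bf v}^+={\bf v}^-+\gamma\nabla\psi$ with $\gamma>0$, whether the pair
enters the ball, leaves it, or is reflected. For a mirror $\psi$ is affine.
Consider a variation of the trajectory, and let $\delta t$ and ${\bf y}$ be
the variations of the time and the point of a collision. Then
$${\bf y}=\delta{\bf x}^\pm+{\bf v}^\pm\delta t,\qquad
{\bf y}\cdot\nabla\psi=0,\qquad
{\bf v}^+\!\cdot\delta{\bf v}^+={\bf v}^-\!\cdot\delta{\bf v}^-,$$
the last equality by the conservation of energy. Therefore
$$\delta{\bf x}^+\!\cdot\delta{\bf v}^+-\delta{\bf x}^-\!\cdot\delta{\bf v}^-
=\gamma\,{\bf y}\cdot(\nabla^2\psi){\bf y}\ge0 .$$
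In free flight, $\delta{\bf x}\cdot\delta{\bf v}$ has the derivative
$|\delta{\bf v}|^2$. So a variation with $\delta{\bf x}=0$ and
$\delta{\bf v}\ne0$ at time $t_k$ has $\delta{\bf x}(s)\ne0$ for every
$s\ne t_k$.

Thus, for fixed ${\bf x}$, the map $({\bf v},s)\mapsto y_p(s)$ is a submersion
on each interval of free flight, up to its endpoints other than $t_k$. The
preimage of $\pm y_{p_k}(t_k)$ has dimension $3N-2$, and its projection to the
${\bf v}$-space has measure zero. This proves (\ref{norec}).

Now fix a typical initial state. Given typical data, build a trajectory as
follows. At time $t_k$ place a ball of radius $h$, with center $a_k$, so that
$y_{p_k}$ is just hitting it with the impact parameter $hb_k$. Let the pair
scatter on it, and continue. Each scattering takes the time $O(h)$, so this
trajectory converges to the path of the noisy gas as $h\to0$. By
(\ref{norec}), for small $h$ the balls around the points $\pm a_k$ are met at
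no other moment, and their centers are more than $3h$ apart.

This is the true trajectory for $V+W_h$ if the cloud contains the $\pm a_k$,
and has no other center within $3h$ of them or within $h$ of the curves
$\pm y_p$. The intensity of this excluded set is at most $J+o(1)$, where
$$J=\int_0^t\sum_p\pi\kappa(y_p)|\dot y_p|\,ds .$$
The change of variables from the centers to the data is triangular, with
$da_k=h^2|u_k|\,dt_k\,db_k$. So, after averaging over the cloud, the data of
the true trajectory have a density whose lower limit is at least
$e^{-J}\prod_k\kappa(y_{p_k}(t_k))|u_k|$. This is the density of the data for
the noisy gas, and its total mass is one. By Fatou's lemma, the averaged law
of the state at time $t$ converges weakly to that of the noisy gas.

The volume of the support of $W_h$ tends to zero in probability. So the Gibbs
state for $V+W_h$ converges to that for $V$ in total variation, and the mean
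over the cloud of $\E(g'g_t)$ has the required limit. Finally, apply the same
argument to two gases which do not interact with each other and use the same
cloud. Nothing changes, except that only pairs within one gas are considered.
The limit consists of two independent noisy gases. Hence the mean of
$(\E g'g_t)^2$ converges to the square of the limit, and Theorem 7 is proven.

\medskip

{\bf 6. }Define $\Psi^{\rm loc}$ and $\Psi^{\rm ext}$ for the noisy gas by
(\ref{psi}), with $P_tf$ and $P_tF$ in place of $f_t$ and $F_t$.

\medskip

{\bf Theorem 8. }{\sl Fix $V,A,z,\beta,\nu$ and a bounded local $f$. Choose
$c$ so that $F=f-c\cdot{\bf e}$ is orthogonal to all ${\bf e}^a$ in the space
$\HH$ of the potential $V$. Then for the noisy gas $\Psi^{\rm loc}$ and
$\Psi^{\rm ext}$ tend to zero along every sequence with $\lambda\to0$ and
$L\to\infty$.}

\medskip

As in [OVY] and [FFL], the noise will control the velocities, and then the
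flow will control the positions. We treat the two quantities together, and
speak of the local and the extensive case. Put $\bar F=f-\E f$ in the local
case. In the extensive case put $\bar F=\int_{\T_L}T_x(F-\E F)\,dx$ and
$\nu=0$. Let
$$Q=\lambda(\lambda+i\nu-\LL-{\cal S})^{-1}\bar F .$$
Then $\Psi^{\rm loc}={\rm Re}\,\E(Qf)$ and $\Psi^{\rm ext}=\E(QF)$. If $\DD$
is the Dirichlet form of ${\cal S}$, then
$$\|Q\|_2\le\|\bar F\|_2,\qquad \DD(Q)\le\lambda\|\bar F\|_2^2 .$$
In the extensive case $\|\bar F\|_2^2\le CL^3$, and $Q$ is translation
invariant. So in both cases the part of $\DD(Q)$ which comes from the pairs
with a particle in a given bounded set is $O(\lambda)$.

A {\it test function} is an $\FF_\Lambda$-measurable function bounded by
$C^{1+N_\Lambda}(1+\sum_{x_i\in\Lambda}|v_i|)^C$, where $\Lambda$ is a cube
and $N_\Lambda$ is the number of particles in it. For such $g$ let $q(g)$ be
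the limit of $\E(Qg)$ along an arbitrary free ultrafilter on our sequence. It
is enough to prove that $q=0$.

Below, $\E$ refers to the Gibbs state of $V$ in $\R^3$. We have $q(1)=0$. By
(G1)--(G3), the functional $q$ is bounded on $L^2(\mu)$ in the local case. In
the extensive case it is bounded on $\HH$, and
$q({\bf e})=\ip F{\bf e}=0$ by the conservation laws of the noisy gas. We
need four further properties.

\medskip

(a) {\it For every cube $\Lambda$ of side at least one, $q(g)=\E(Q_\Lambda g)$
for $\FF_\Lambda$-measurable test functions $g$, where $Q_\Lambda$ is
$\FF_\Lambda$-measurable and $\|Q_\Lambda\|_2\le C|\Lambda|^{3/2}$.}

Only the extensive case needs a proof. Let $\Lambda^+$ be the
$A$-neighborhood of $\Lambda$. The function $\hat g=\E(g|\FF_{\Lambda^c})$ is
$\FF_{\Lambda^+}$-measurable. Comparing an arbitrary boundary condition with
the event that $\Lambda^+\setminus\Lambda$ is empty, we get
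$|\hat g|\le e^{z|\Lambda^+|}\E|g|$. When $\Lambda^+$ and $\Lambda^++x$ are
disjoint, $\Cov(g,T_xg)=\Cov(\hat g,T_x\hat g)$. So (G3) gives
$$|\Cov(g,T_xg)|\le\|g\|_2^2\min(1,e^{C|\Lambda|-c|x|}),$$
and $\|g\|^2_\HH\le C|\Lambda|^3\|g\|_2^2$.

\medskip

(b) {\it If $x_i,x_j\in\Lambda$ and $|x_i-x_j|>A$, then $Q_\Lambda$ is
unchanged by rotations of $v_i-v_j$ with $v_i+v_j$ fixed. In particular, it is
unchanged by the exchange of $v_i$ and $v_j$.}

Let $\psi_{ij}$ be a bounded function of such a pair and of the configuration
in $\Lambda$, vanishing for small $|v_i-v_j|$. The Cauchy--Schwarz inequality
for $\DD$ gives $q(\sum(K_{ij}-1)\psi_{ij})=0$. Hence
$K_{ij}Q_\Lambda=Q_\Lambda$.

\medskip

(c) {\it If a test function $g$ is absolutely continuous along trajectories,
and its derivative $\LL g$ is a test function, then $q(\LL g)=-i\nu q(g)$.}

To see this, multiply the equation for $Q$ by $g$ and take the expectation.
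The term with ${\cal S}$ is $O(\lambda^{1/2})$, again by the Cauchy--Schwarz
inequality, and the terms with the factor $\lambda$ are $O(\lambda)$.

\medskip

(d) {\it Put $q_\infty=0$ in the local case and $q_\infty=q$ in the extensive
case. For test functions $g,g'$,
$$q(g\,T_yg')\to q(g)\,\E g'+q_\infty(g')\,\E g\qquad
\hbox{as }|y|\to\infty .$$}

In the local case, $g\,T_yg'$ converges weakly to $g\,\E g'$ in $L^2$, by
(G3). In the extensive case we may suppose that $\E g=\E g'=0$, and we have to
show that $g\,T_yg'\to0$ weakly in $\HH$. Its norm is bounded, since its
covariance with its translate by $x$ is exponentially small in the distance
from $x$ to $\{0,y,-y\}$. For a bounded local $g''$, the covariance
$\Cov(g\,T_yg',T_xg'')$ is exponentially small in the distance from $x$ to
$\{0,y\}$. It is also exponentially small in $|y|$, because one of the points
$0,y$ is at distance at least $|y|/2$ from the other one and from $x$. So its
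integral over $x$ tends to zero.

\medskip

In the extensive case the functionals $\ip{{\bf e}^a}\cdot$ also have the
properties (a)--(d). Indeed, they arise when $Q$ is replaced by the centered
total number, momentum or energy. We shall subtract multiples of them from
$q$, and show that nothing remains. This will prove that the original $q$ is a
combination of these functionals, and then $q({\bf e})=0$ gives $q=0$. In the
local case no subtraction will be needed.

\medskip

{\it The velocities.} Let $\chi(x,\omega)$ be bounded, local, and compactly
supported in $x$. Let $\alpha(v)$ be bounded. Put
$$X(\chi,\alpha)=\sum_i\chi(x_i,\omega\setminus i)\,\alpha(v_i).$$
Choose $\theta=\theta(x)$ with $\E X(\theta,1)=1$. For large $|y|$, the
exchange of velocities in (b) gives
$$q\big(X(\chi,\alpha)\,T_yX(\theta,1)\big)
=q\big(X(\chi,1)\,T_yX(\theta,\alpha)\big).$$
Suppose that $\int\alpha m\,dv=0$, and let $|y|\to\infty$. By (d),
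$$q(X(\chi,\alpha))=\E X(\chi,1)\ q_\infty(X(\theta,\alpha))
=\E X(\chi,1)\int\phi\,\alpha\,m\,dv .$$
Here $\phi\in L^2(m\,dv)$ has mean zero and does not depend on $\chi$; it
exists by (a). Since $\chi$ and $\alpha$ are arbitrary, the function
$Q_\Lambda-\sum_{x_i\in\Lambda}\phi(v_i)$ depends on none of the velocities.

In the local case $\phi=0$. In the extensive case (b) shows that
$\phi(v)+\phi(v')$ depends only on $v+v'$ and $|v|^2+|v'|^2$. By the theorem
on collision invariants [CIP, Sec. 3.1], a measurable function with this
property is a linear combination of $1$, $v$ and $|v|^2$. So, after
subtracting a combination of $\ip{{\bf e}^1}\cdot,\dots,\ip{{\bf e}^4}\cdot$,
we may suppose that all $Q_\Lambda$ depend only on the positions.

Let $G$ be a smooth function, bounded with its derivatives, of finitely many
sums $\sum_k\theta(x_k)$ with $\theta\in C_0^\infty(\Lambda)$. Then $\LL G$ is
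odd in the velocities, and (c) gives $\nu q(G)=0$. This finishes the proof if
$\nu\ne0$. From now on $\nu=0$.

\medskip

{\it Moving a particle.} Let $\Lambda''\subset\Lambda'\subset\Lambda$ be
concentric open cubes, each at the distance $A$ from the complement of the
next. We claim that for almost every $\omega$ the function
$x\mapsto Q_\Lambda(\omega\cup x)$ is almost everywhere constant in
$\Lambda''$.

Let $n=1$ or $2$. Let $\LL_n$ and $H_n$ be the generator and the energy of $n$
particles moving alone. Let $\varphi$ be a bounded function with compact
support in $(\Lambda'\times\R^3)^n$, Lipschitz along their flow. Such
functions are obtained by averaging continuous ones along the flow over a
short time. Let $0\le\zeta\le1$ be smooth, vanish near the spheres of $V$, and
equal one outside a small neighborhood of them. With $G$ as above, put
$$g=\sum_I\varphi(x_I,v_I)\,G(\omega\setminus I)
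\prod_{i\in I,\ k\notin I}\zeta(x_i-x_k)\,e^{\beta V(x_i-x_k)},$$
where $I$ runs over ordered $n$-tuples of distinct particles. The term with
index $I$ vanishes near every collision of a particle of $I$ with a particle
outside $I$. So (c) applies to $g$.

In $\LL g$, the terms which come from the motion of the particles $k\notin I$
are linear in $v_k$, and $q$ vanishes on them. By (\ref{gnz}), the other terms
give
$$\E\Big[G(\omega)\int Q_\Lambda(\omega\cup x_I)\,
\LL_n\Big(\varphi\prod_{i,k}\zeta(x_i-x_k)\Big)e^{-\beta H_n}dx_I\,dv_I\Big]=0.$$
Since $G$ is arbitrary, the inner integral vanishes for almost every $\omega$,
simultaneously for countably many $\varphi$ and $\zeta$.

Let $O_\omega$ be the cube $\Lambda'$ with the spheres of the functions
$V(\cdot-x_k)$, $x_k\in\omega$, removed. We have shown that
$Q_\Lambda(\omega\cup x_I)$ is invariant under the flow of $n$ particles as
long as they stay in $O_\omega$. It does not depend on the velocities, and
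fast pairs cross the barriers between them. Hence it is locally constant on
$O_\omega^n$.

For $n=1$ this says that $x\mapsto Q_\Lambda(\omega\cup x)$ is locally
constant off the spheres. For $n=2$, by (\ref{gnz}), we may take a particle of
$\omega$ as the second one. Then we see that this function has no jump at the
points of $\Lambda''$ which lie on only one sphere. The remaining points lie
on finitely many circles, which do not disconnect $\Lambda''$. The claim
follows.

\medskip

{\it Removing a particle.} For a bounded local function $G$ of the positions,
and $\theta\in C_0^\infty$ with $z\int\theta\,dx=1$, put
$$I(\theta,G)=\sum_i\theta(x_i)\,G(\omega\setminus i)\,
e^{\beta\sum_{k\ne i}V(x_i-x_k)} .$$
By (\ref{gnz}), $\E I(\theta,G)=\E G$. If $G$ is $\FF_\Lambda$-measurable and
$\theta$ is supported in $\Lambda''$, then also
$$q(I(\theta,G))=z\int\theta(x)\,\E\big[Q_\Lambda(\omega\cup x)G(\omega)\big]dx .$$
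By the claim, applied in large cubes, this number does not depend on $\theta$.
If we translate $\theta$ by a large $y$, then $I(\theta,G)$ becomes
$G\,T_yI(\theta,1)$. So (d) gives
$$q(I(\theta,G))=q(G)+c_0\,\E G,\qquad c_0=q_\infty(I(\theta,1)).$$
In the local case $c_0=0$. For the functional $\ip{{\bf e}^0}\cdot$ we have
$c_0=1$, by (\ref{gnz}), and its densities depend only on the positions. So
after one more subtraction we may suppose that $c_0=0$ in both cases.

Then $Q_\Lambda(\omega\cup x)=Q_\Lambda(\omega)$ for almost all $\omega$ and
$x\in\Lambda''$. Thus $Q_\Lambda$ does not depend on the particles in
$\Lambda''$. For a bounded local $g$ with $\E g=0$ we obtain
$$|q(g)|\le\|Q_\Lambda\|_2\ \big\|\E(g|\FF_{(\Lambda'')^c})\big\|_2 .$$
By (a) and (G4), the right hand side tends to zero as $\Lambda$ increases to
$\R^3$. Theorem 8 is proven.

\medskip

{\bf 7. }We can now prove Theorem 4. First note that, for fixed $\lambda$ and
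$c$, the quantities (\ref{psi}) in $\R^3$ are continuous in
$p=(z,\beta,\nu)$, uniformly over the potentials in $\VV$. Indeed, by Section
4 they are uniformly approximated by the same quantities on a fixed torus,
with the potential truncated. There the flow does not depend on $p$. The
density of $\mu$ depends on $(z,\beta)$ equicontinuously, since the potential
energy of $N$ particles lies between $0$ and $MN^2$.

Take $A$ so large that $V$ is supported in $B_{A-1}$, and that the number
$2\int_{|a|>A}e^{-|a|}da$ is less than $\eta$ and less than the difference
between $M$ and the sum (\ref{class}) for $V$. Then make the following
choices, in this order.

1. For every $p\in K$ choose $c_p$ as in Theorem 8. Choose $\lambda_p$ so
that both quantities $\Psi$ for the noisy gas are less than $\eta/4$ for all
large $L$.

2. Choose a neighborhood of $p$ in which the quantities (\ref{psi}) in $\R^3$,
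with these $\lambda_p$ and $c_p$, vary by less than $\eta/4$ for every
potential in $\VV$. Finitely many such neighborhoods, of points
$p_1,\dots,p_n$, cover $K$.

3. Choose $L$ large enough for item 1 at $p_1,\dots,p_n$. By Section 4 we may
also require the following at these points: the quantities (\ref{psi}) for a
system on $\T_L$ and for a system in $\R^3$ differ by less than $\eta/4$
whenever their potentials agree in $B_{L/4}$.

4. Let $h\to0$. By Theorem 7 and dominated convergence in $t$, the quantities
(\ref{psi}) for $V+W_h$ on $\T_L$ converge in probability to those for the
noisy gas. For $\Psi^{\rm ext}$ we apply Theorem 7 to $\int T_xf\,dx$. The
terms containing ${\bf e}$ do not depend on $t$, and they converge because the
Gibbs states and the energies do. By Markov's inequality, the sum
(\ref{class}) for $W_h$ is at most $2\int_{|a|>A}e^{-|a|}da$ with probability
at least $1/2$. So there is a realization $W=W_h$ which satisfies this bound,
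and for which the errors at $p_1,\dots,p_n$ are less than $\eta/4$.

Put $A'=L/2$. For every potential in $\VV$ equal to $V+W$ in $B_{A'}$, and
every $p\in K$, both quantities (\ref{psi}) in $\R^3$ are less than $\eta$
for one of the pairs $(\lambda_{p_k},c_{p_k})$. Now (\ref{spec}) gives
(\ref{goal}). This proves Theorem 4, and with it Theorems 1 and 2.

\medskip

{\bf 8. }Theorem 3 is deduced from Theorem 2 along the lines of [Sp]. Since
the forces are impulsive, we use currents integrated over the time $[0,\tau]$.
For a cluster $G$ of the infinite motion, let $x_G$ be the lexicographically
first of its initial positions. Put
$$j^a_\alpha=\frac1\tau\sum_{G:\ x_G\in[0,1)^3}\
\Big[\sum_{i\in G}e_i^a\,(x_i-x_G)_\alpha\Big]_{t=0}^{t=\tau}.$$
By Theorem 5 and the proof of (\ref{window}), these functions are quasi-local.
For a quasi-local $g$ put
$$Y_t^\eps(g;\varphi)=\eps^{3/2}\int\varphi(\eps x)\,(T_xg_{t/\eps}-\E g)\,dx .$$
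The variance of this field tends to $\|g\|_\HH^2\|\varphi\|_2^2$ as
$\eps\to0$.

The sum $\sum_{i\in G}e_i$ is conserved. So Taylor's formula at the points
$\eps x_G$ gives
\begin{equation}\label{cont}
Y^\eps_{\eps\tau}(\varphi)-Y^\eps_0(\varphi)
=\eps\tau\sum_{a,\alpha}Y^\eps_0(j^a_\alpha;\partial_\alpha\varphi_a)+O(\eps^2)
\qquad\hbox{in }L^2(\mu).
\end{equation}
Indeed, the remainder is $\eps^{7/2}$ times a sum over unit cubes of centered,
uniformly quasi-local variables, whose norms decay rapidly outside a region
of volume $O(\eps^{-3})$; and (G3) applies. In the same way, the increment of
$Y^\eps(\varphi)$ over any shorter time is $O(\eps)$.

Let us compute $\Pi j$. Consider the five-parameter family of Gibbs states
with activity $z$, inverse temperature $\beta$ and mean velocity $u$. The
derivatives of $\E j$ and $\E{\bf e}$ with respect to the parameters conjugate
to ${\bf e}$ are $\ip j{\bf e}$ and $\ip{\bf e}{\bf e}$. This is immediate on
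a torus, and passes to the limit because the estimates of Section 4 are
locally uniform in the parameters. The matrix $\ip{\bf e}{\bf e}$ is
invertible for small $z_0$, since the velocities are independent of the
positions, and $\ip{{\bf e}^0}{{\bf e}^0}=z\partial_z\rho=z+O(z^2)$, uniformly
in $\beta$, by the Mayer expansion. So by Theorem 2,
$$\Pi j_\alpha=\frac{\partial\,\E j_\alpha}{\partial\,\E{\bf e}}\ {\bf e}.$$

For $u=0$ the mean currents of mass and energy vanish, by the symmetry
$(x,v)\mapsto(-x,-v)$. Let the matrix ${\sf P}$ be the mean momentum current.
By the Galilean invariance, the mean currents for any $u$ are
$(\rho u,\ \rho u\otimes u+{\sf P},\ Eu+{\sf P}^Tu)$.

The covariance of $Y^\eps_t(\varphi)$ and $Y^\eps_t(\varphi')$ does not depend
on $t$. Insert (\ref{cont}) and collect the terms of order $\eps$. This gives
\begin{equation}\label{sym}
\ip{j^a_\alpha}{{\bf e}^b}=\ip{{\bf e}^a}{j^b_\alpha}.
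\end{equation}
For $b=0$ and $a=1,2,3$ it reads
$z\partial_z{\sf P}=\beta^{-1}\rho\,{\rm Id}$. Also ${\sf P}=O(z)$, by Theorem
5. Hence ${\sf P}=P\,{\rm Id}$, where $P=\beta^{-1}\int_0^z\rho\,dz'/z'$ is
the thermodynamic pressure. Thus $\Pi j_\alpha={\sf A}_\alpha{\bf e}$. By
(\ref{sym}) the system for $\varphi_t$ is symmetrizable, so $\varphi_t$ is a
Schwartz function.

Put $g_\alpha=j_\alpha-{\sf A}_\alpha{\bf e}$ and
$Z(s)=Y^\eps_s(\varphi_{t-s})$. By (\ref{cont}) and the equation for
$\varphi_t$,
$$\frac{Z(s+\eps\tau)-Z(s)}{\eps\tau}
=\sum_{a,\alpha}Y^\eps_s(g^a_\alpha;\partial_\alpha\varphi_{t-s,a})+O(\eps).$$
Integrate over $0\le s\le t$. The left hand side gives
$Y^\eps_t(\varphi)-Y^\eps_0(\varphi_t)+O(\eps)$. On the right hand side,
divide $[0,t]$ into intervals of length $\eps t_0$, and freeze the test
function on each of them. By stationarity, the upper limit of the $L^2$-norm
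as $\eps\to0$ is at most
$$C\sum_{a,\alpha}\Big\|\frac1{t_0}\int_0^{t_0}g^a_\alpha\circ\Phi_s\,ds\Big\|_\HH,$$
with $C$ independent of $t_0$. Since $\Pi g_\alpha=0$, this tends to zero as
$t_0\to\infty$, by von Neumann's ergodic theorem. Theorem 3 is proven.

\medskip

{\bf 9. }The construction gives no rate of decay of correlations, and we do
not know whether the flow is strongly mixing. The infinite range is used in
Theorem 8, where each particle can exchange its velocity with arbitrarily
distant ones. The lack of radial symmetry is used in Theorem 7, where the
positions of the small barriers supply the randomness. It is natural to expect
that Theorems 1--3 hold for every $V_0\ne0$ without any tail, and for hard
spheres at small density. Our method does not reach these cases.

\bigskip
\bigskip

\centerline{LIST OF REFERENCES}
\medskip

[AGL] M. Aizenman, S. Goldstein, J. L. Lebowitz, {\it Ergodic properties of an
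infinite one dimensional hard rod system}, Comm. Math. Phys. {\bf 39} (1975),
289--301.

[Al] R. Alexander, {\it Time evolution for infinitely many hard spheres},
Comm. Math. Phys. {\bf 49} (1976), 217--232.

[A-K] D. V. Anosov, A. B. Katok, {\it New examples in smooth ergodic theory.
Ergodic diffeomorphisms}, Trans. Moscow Math. Soc. {\bf 23} (1970), 1--35.

[BGS] T. Bodineau, I. Gallagher, L. Saint-Raymond, {\it From hard sphere
dynamics to the Stokes--Fourier equations: an $L^2$ analysis of the
Boltzmann--Grad limit}, arXiv:1511.03057.

[BGSS] T. Bodineau, I. Gallagher, L. Saint-Raymond, S. Simonella, {\it
Dynamics of dilute gases at equilibrium: from the atomistic description to
fluctuating hydrodynamics}, arXiv:2210.11812.

[CIP] C. Cercignani, R. Illner, M. Pulvirenti, {\it The mathematical theory of
dilute gases}, Springer-Verlag, 1994.

[D-R] L. Desvillettes, V. Ricci, {\it Non-Markovianity of the Boltzmann--Grad
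limit of a system of random obstacles in a given force field}, Bull. Sci.
Math. {\bf 128} (2004), 39--46.

[D] B. Doyon, {\it Hydrodynamic projections and the emergence of linearised
Euler equations in one-dimensional isolated systems}, arXiv:2011.00611.

[FFG] R. Fern\'andez, P. A. Ferrari, N. L. Garcia, {\it Perfect simulation for
interacting point processes, loss networks and Ising models}, Stochastic
Process. Appl. {\bf 102} (2002), 63--88.

[FFL] J. Fritz, T. Funaki, J. L. Lebowitz, {\it Stationary states of random
Hamiltonian systems}, Probab. Theory Related Fields {\bf 99} (1994), 211--236.

[G] G. Gallavotti, {\it Rigorous theory of the Boltzmann equation in the
Lorentz gas}, Nota interna 358, Istituto di Fisica, Universit\`a di Roma, 1972.

[G-S] B. M. Gurevich, Yu. M. Suhov, {\it Stationary solutions of the
Bogoliubov hierarchy equations in classical statistical mechanics}, Part 1,
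Comm. Math. Phys. {\bf 49} (1976), 63--96, and subsequent parts.

[L] O. E. Lanford, {\it Time evolution of large classical systems}, Lecture
Notes in Physics, v. 38, Springer-Verlag, 1975, 1--111.

[L-L] O. E. Lanford, J. L. Lebowitz, {\it Time evolution and ergodic
properties of harmonic systems}, Lecture Notes in Physics, v. 38,
Springer-Verlag, 1975, 144--177.

[L-O] C. Liverani, S. Olla, {\it Ergodicity in infinite Hamiltonian systems
with conservative noise}, Probab. Theory Related Fields {\bf 106} (1996),
401--445.

[N-Z] X. X. Nguyen, H. Zessin, {\it Integral and differential
characterizations of the Gibbs process}, Math. Nachr. {\bf 88} (1979),
105--115.

[OVY] S. Olla, S. R. S. Varadhan, H.-T. Yau, {\it Hydrodynamical limit for a
Hamiltonian system with weak noise}, Comm. Math. Phys. {\bf 155} (1993),
523--560.

[O-X] S. Olla, L. Xu, {\it Equilibrium fluctuation for an anharmonic chain
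with boundary conditions in the Euler scaling limit}, Nonlinearity {\bf 33}
(2020), 1466--1498.

[P-S] M. Pulvirenti, S. Simonella, {\it Some considerations on the
fluid-dynamical limit of particle systems}, arXiv:2609.18550.

[Sim] N. Sim\'anyi, {\it Singularities and non-hyperbolic manifolds do not
coincide}, Nonlinearity {\bf 26} (2013), 1703--1717.

[S1] Ya. G. Sinai, {\it Dynamical systems with elastic reflections}, Russian
Math. Surveys {\bf 25} (1970), no. 2, 137--189.

[S2] Ya. G. Sinai, {\it Ergodic properties of a gas of one-dimensional hard
rods with an infinite number of degrees of freedom}, Funct. Anal. Appl.
{\bf 6} (1972), 35--43.

[S3] Ya. G. Sinai, {\it Construction of cluster dynamics for dynamical systems
of statistical mechanics}, Vestnik Moskov. Univ. Ser. I {\bf 29} (1974),
152--158.

[Sp] H. Spohn, {\it Large scale dynamics of interacting particles},
Springer-Verlag, 1991.

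[V-S] K. L. Volkovysskii, Ya. G. Sinai, {\it Ergodic properties of an ideal
gas with an infinite number of degrees of freedom}, Funct. Anal. Appl. {\bf 5}
(1971), 185--187.

\end{document}
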